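# The Willmore flow from weak immersions: well-posedness and a universal lifespan

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the parametric Willmore flow of Palmurella and Rivière can be started from every weak Lipschitz $W^{2,2}$ immersion of a closed oriented surface, in any genus and codimension. The solution is unique, up to the natural gauge freedom, under an energy inequality. If intrinsic balls of radius $\rho$ carry total curvature at most $\beta<\beta_m$, the lifespan is at least $c(m,\beta)\rho^4$. In $\mathbb R^3$ the threshold is $\beta_3=8\pi$. No constant depends on the genus, the total energy, the systole or the conformal factor. The main tool is a lifespan and stability theorem that assumes only a Reifenberg-type flatness condition.

## 1. Introduction

### 1.1 Setting

Let $\Sigma$ be a closed connected oriented surface and let $m\ge3$. For an immersion $f$ into $\mathbb R^m$ we write $g,\mu,K,A$ for the induced metric, area measure, Gauss curvature and second fundamental form. Let $H=\operatorname{tr}_gA$, let $A^\circ$ be the trace-free part of $A$, and put
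$$W(f)=\tfrac14\int|H|^2d\mu,\qquad V=-\Delta H-\langle A^\circ_{ij},H\rangle A^\circ_{ij}.$$
Here $\nabla$ and $\Delta$ use the normal connection. A *flow* is a smooth solution of $\partial_tf=V$. A *Willmore surface* is an immersion with $V=0$.

A smooth metric $h$ is *normalized* if it has curvature $\pm1$, or is flat with area one. Its systole $\operatorname{sys}h$ is the length of its shortest closed geodesic. A symmetric tensor is *TT* if it is the real part of a holomorphic quadratic differential. A *parametric Willmore flow* is a smooth family of immersions $\Phi(t)$ and normalized metrics $h(t)$ with
$$(\partial_t\Phi)^\perp=V,\qquad g_\Phi=e^{2\alpha}h,\qquad \partial_th\ \text{ TT}.$$
This is the system of [PR2], up to a constant factor in time. Indeed, if $\partial_t\Phi=V+d\Phi(U)$, then differentiating the conformality condition gives $\partial_th=(\mathcal L_Uh)^\circ-2e^{-2\alpha}\langle A^\circ,V\rangle$. The TT part of this identity and its orthogonal complement are the equations for $h$ and $U$ in [PR2].

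A *weak conformal immersion* is a pair $(\Phi,h)$ with $h$ normalized, $\Phi\in W^{2,2}(\Sigma,\mathbb R^m)$, and $g_\Phi=e^{2\alpha}h$ for some $\alpha\in L^\infty$. Every weak Lipschitz $W^{2,2}$ immersion has such a parametrization, and $\alpha$ is continuous [MS, Hél, Ri].

Balls $B_r(p)$ are always intrinsic balls of the induced metric. Our hypothesis is
$$\int_{B_\rho(p)}|A|^2d\mu\le\beta\quad\text{for all }p.\tag{$\mathrm E_{\beta,\rho}$}$$
Given $\beta>0$, every weak conformal immersion satisfies it for small $\rho$.

### 1.2 Previous results

There are two lifespan theorems in terms of curvature concentration for smooth closed initial surfaces.

* Kuwert and Schätzle [KS2] obtain a lifespan $c(m)\rho^4$ if $\int|A|^2\le\varepsilon(m)$ on the preimage of every *ambient* ball of radius $\rho$. The constant $\varepsilon(m)$ is small and not explicit.
* Palmurella and Rivière [PR2, Theorem 1] obtain a lifespan $cR^4$ for the parametric flow, together with a lower bound for the systole, if $\int|A|^2\le\beta$ on $h_0$-balls of radius $R<\sigma$. Their $\beta,\sigma,c$ depend on $m$, the genus, $W(\Phi_0)$, $\operatorname{sys}h_0$ and $\|\alpha_0\|_\infty$. They leave the extension to weak immersions to future work.

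For weak immersions, existence is proved in [PR1] for spheres in $\mathbb R^3$ with small $\int|A^\circ|^2$. Uniqueness for nonsmooth data is left open there. Other results for rough data treat graphs with small Lipschitz norm [KL, Gu] and $C^{1+\alpha}$ hypersurfaces [LSS]. For the clamped boundary problem, Blatt and Schlierf [BS] recently bounded the lifespan in terms of a Hölder seminorm of the normal and the boundary data.

### 1.3 New results

Let $\beta_m$ be the infimum of $\int|A|^2d\mu$ over all complete connected oriented Willmore surfaces in $\mathbb R^m$, other than planes, on which every $\nabla^jA$ is bounded.

**Theorem A.** *We have $0<\beta_m\le8\pi$ and $\beta_3=8\pi$. For $0<\beta<\beta_m$ there are constants $c,\Lambda,\Theta>0$, depending only on $m$ and $\beta$, with $\Lambda,\Theta\to0$ as $\beta\to0$, such that the following holds. Let $(\Phi_0,h_0)$ be a weak conformal immersion satisfying $(\mathrm E_{\beta,\rho})$.*

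1. *There is a parametric Willmore flow $(\Phi,h)$ on $(0,c\rho^4]$ such that, as $t\to0$,*
$$\Phi(t)\to\Phi_0\ \text{in }W^{2,2},\qquad\alpha(t)\to\alpha_0\ \text{uniformly},\qquad h(t)\to h_0\ \text{in }C^\infty.$$
*If $\Phi_0$ is smooth, the solution can be taken smooth up to $t=0$.*

2. *It satisfies $|A|\le\Lambda t^{-1/4}$. For each $t$ there is an $e^{\Theta/2}$-bi-Lipschitz homeomorphism $(\Sigma,g_{\Phi(t)})\to(\Sigma,g_{\Phi_0})$ homotopic to the identity. In positive genus,*
$$e^{-\Theta}\operatorname{sys}h_0\le\operatorname{sys}h(t)\le e^{\Theta}\operatorname{sys}h_0.$$

3. *Let $(\Phi',h')$ be any parametric Willmore flow on $(0,T']$ such that, as $t\to0$,*
$$h'(t)\to h_0\ \text{in }C^\infty,\qquad\Phi'(t)\rightharpoonup\Phi_0\ \text{in }W^{1,2},\qquad\limsup W(\Phi'(t))\le W(\Phi_0).$$
*Then on the common time interval $h'=h$ and $\Phi'(t)=\Phi(t)\circ\theta_t$. Here $\theta_t$ is the identity in genus at least two, a translation in genus one, and a Möbius map in genus zero.*

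Theorem A contains both lifespan bounds above. An intrinsic ball lies in the preimage of an ambient ball of the same radius. Also, an $h_0$-ball of radius $R$ contains the concentric intrinsic ball of radius $e^{\min\alpha_0}R$. So under the hypothesis of [PR2] we obtain the lifespan
$$c(m,\beta)\,e^{4\min\alpha_0}R^4,$$
with no restriction on $R$, and with any $\beta<8\pi$ when $m=3$. The systole bound of [PR2] follows by taking $\beta$ small.

The constant $8\pi$ is optimal for the curvature estimate in part 2, because round spheres are stationary and satisfy $(\mathrm E_{8\pi,\rho})$ for every $\rho$. We do not claim that it is optimal for the lifespan alone. Branched initial data are not treated here.

Combining Theorem A with [KS3, Theorem 5.2] shows that the flow from any weak immersion $S^2\to\mathbb R^3$ with $W\le8\pi$ is global and converges, after reparametrization, to a round sphere.

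The second theorem needs no integral assumption. Call a map $f$ from a surface to $\mathbb R^m$ *$(\varepsilon,\rho)$-flat* if, for every connected set $E$ with $\operatorname{diam}f(E)\le\rho$, the set $f(E)$ lies within distance $\varepsilon\operatorname{diam}f(E)$ of an affine 2-plane. Define the Fréchet distance
$$d_F(f,\tilde f)=\inf_\phi\|\tilde f\circ\phi-f\|_\infty,$$
where $\phi$ ranges over the homeomorphisms of $\Sigma$ homotopic to the identity. A *$\Lambda$-flow* is a flow on $\Sigma\times(0,T]$ with $|A|\le\Lambda t^{-1/4}$. Such a flow extends continuously to $t=0$, by Corollary 3.2 below.

**Theorem B.** *There are positive constants $\varepsilon_0,c_0,\Lambda_0,C,C_j$, depending only on $m$ (and $j$), with the following properties.*

1. *The flow from a smooth $(\varepsilon,\rho)$-flat immersion of $\Sigma$, with $\varepsilon\le\varepsilon_0$, exists on $[0,c_0\rho^4]$ and satisfies $|\nabla^jA|\le C_j\varepsilon\,t^{-(j+1)/4}$ for all $j\ge0$.*

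2. *If $f,\tilde f$ are $\Lambda_0$-flows on $(0,T]$ and $\delta=d_F(f(0),\tilde f(0))$, then*
$$d_F(f(t),\tilde f(t))\le C\big(\delta+\delta^{1/2}t^{1/8}\big).$$
*If $\delta=0$, then $\tilde f\circ\psi=f$ for a time-independent diffeomorphism $\psi$ homotopic to the identity.*

3. *If $f_0$ is a uniform limit of smooth $(\varepsilon_0,\rho)$-flat immersions, there is a $\Lambda_0$-flow on $(0,c_0\rho^4]$ with $d_F(f(0),f_0)=0$.*

Part 3 covers all $C^1$ immersions. It also covers small normal graphs of Zygmund class over smooth embedded surfaces, and these can be nowhere differentiable.

**Sources of ideas.** Theorem B is a fourth-order analogue of Hershkovits' theorem on mean curvature flow of Reifenberg sets [Her]. From that paper we take the use of wide parabolic cylinders and the form of the separation estimate. His separation argument uses the maximum principle; Lemma 2.1(b) replaces it here. The time-weighted norms are in the spirit of [KL]. Section 5 uses an intrinsic version of Simon's monotonicity identity [Si]. The principle that small total curvature forces flatness goes back to [Si, To, MS]. Localized energy identities and stationary blow-ups come from [KS1, KS2], and the treatment of the curve $h(t)$ follows [RT].

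## 2. Local graphs and a linear estimate

Constants $C,C_j$ depend only on $m$ (and $j$) unless stated otherwise. The scaling $f\mapsto\lambda f(\cdot,\lambda^{-4}t)$ preserves the flow and the quantities $\int|A|^2d\mu$ and $\iint|V|^2d\mu\,dt$.

We use the following standard facts [KS2]. A smooth closed initial surface has a unique maximal flow, which continues as long as all $\nabla^jA$ stay bounded. It satisfies $\frac d{dt}W=-\frac12\int|V|^2d\mu$ and
$$\partial_tg=-2\langle A,V\rangle,\qquad\partial_t^\perp H=\Delta V+\langle A_{ij},V\rangle A_{ij},\qquad\big|\partial_t|A|\big|\le|\nabla^2V|+C|A|^2|V|.\tag{2.1}$$
On a compact time interval, bounds for all $\nabla^jA$ propagate $C^j$ bounds for $f$, and a lower bound for $g$, from one time to all times.

Call a flow *bounded* if its surfaces are complete and connected and each $\nabla^jA$ is bounded on compact time intervals. By the previous remark and Cheeger–Gromov compactness, a sequence of pointed bounded flows with uniform such bounds subconverges, after translations, to a bounded flow.

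**Sheets.** Let $f$ be a complete immersion with $|A|\le\kappa$. Let $P$ be a linear 2-plane, $\pi_P$ the orthogonal projection onto $P$, and $D_s\subset P$ the open disc of radius $s$ about $0$. Suppose that $|f(p)|\le\kappa$ and that the tangent plane at $p$ makes an angle at most $\kappa$ with $P$. Let
$$L\ge10,\qquad L\kappa\le\kappa_0,$$
where $\kappa_0=\kappa_0(m)$ is small.

On $B_{10L}(p)$ the tangent planes make an angle at most $CL\kappa$ with $P$. Lifting segments through the local diffeomorphism $\pi_Pf$ gives an embedding $X$ of $\overline D_{2L}$ into the surface, passing through $p$, with
$$f(X(x))=x+u(x),\qquad u(x)\in P^\perp,\qquad|Du|\le CL\kappa\le\tfrac1{10}.$$
We call $u$ the *sheet through $p$*. For $1\le s\le2L$,
$$X(D_s)\text{ is the connected component of }\{|\pi_Pf|<s\}\text{ containing }p,\tag{2.2}$$
since it is connected, open and relatively closed.

Now let $f$ be a bounded flow on $I=[a,1]$, with $0\le a\le\frac12$ and $|\nabla^jA|\le\kappa$ for $j\le3$. Suppose the conditions on $p$ and $P$ hold at time $a$. Since $|V|+|dV|\le C\kappa$, the position and tangent plane at $p$ move by at most $C\kappa$. After decreasing $\kappa_0$, we obtain $X_t$ and $u(x,t)$ on $D_{2L}\times I$, with
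$$|D^ju|\le CL\kappa\quad(1\le j\le5),\qquad V=(\partial_tu)^\perp,\qquad|\partial_tu|\le2|V|\le C\kappa.\tag{2.3}$$

We have $H=g^{ij}(\partial_{ij}u)^\perp$. The normal projection is an isomorphism from $P^\perp$ to the normal space and depends smoothly on $Du$. Hence the flow equation becomes
$$\partial_tu+g^{ij}g^{kl}\partial_{ijkl}u=R_1(Du)*D^2u*D^3u+R_2(Du)*D^2u*D^2u*D^2u,\tag{2.4}$$
where $R_1,R_2$ are smooth and $*$ denotes contractions.

Write $Q_r(x,t)=D_r(x)\times(t-r^4,t]$.

**Lemma 2.1.** *Let $u,\tilde u$ be two such sheets over $P$, and let $\ell:P\to P^\perp$ be affine. Let $v$ be one of $u-\ell$, $u-\tilde u$, $\partial_tu$. The following estimates hold with constants independent of $L$, $a$ and $\kappa$.*

*(a) If $r\le1$ and $Q_r=Q_r(x,t)\subset D_L\times I$, then for all $j\ge0$,*
$$r^j|D^jv(x,t)|\le C_j\Big(r^{-6}\int_{Q_r}|v|^2\Big)^{1/2}.$$

*(b)*
$$\sup_{D_2\times I}|v|\le C\sup_{D_L}|v(\cdot,a)|+C(L^{-1}+L\kappa)\sup_{D_L\times I}|v|.$$

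*Proof.* Let $\Delta_0$ be the flat Laplacian. By (2.3) and (2.4), in each case $v$ solves a linear system
$$\partial_tv+\Delta_0^2v=\sum_{j=1}^4b_j*D^jv,\qquad\sum_j|b_j|+|Db_4|\le CL\kappa.\tag{2.5}$$
The top coefficient $b_4=\delta^{ij}\delta^{kl}-g^{ij}g^{kl}$ acts as a scalar on the components of $v$.

(a) Rescale $Q_r$ to $Q_1$. This preserves (2.3) and (2.4). Interpolation between the bounds for $\partial_tu$ and $D^5u$ shows that $Du$ and $D^2u$ are uniformly Hölder continuous in space and time. Regard (2.4) as a linear parabolic system for $u$ whose coefficients depend on $Du$ and $D^2u$. Repeated use of the interior Schauder estimates [So] bounds all derivatives of $u$ of positive order on $Q_{3/4}$. The same holds for $\tilde u$. So the coefficients of (2.5) are bounded in every $C^j(Q_{3/4})$. Now (a) follows from the interior $L^2$ estimates for linear parabolic systems and Sobolev embedding.

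(b) Let $M=\sup_{D_L\times I}|v|$. Part (a) with $r^4=t-a$ gives $|D^jv|\le C_jM(t-a)^{-j/4}$ on $D_{L-1}$. Choose $\zeta\in C_c^\infty(D_{L-1})$ with $0\le\zeta\le1$, $\zeta=1$ on $D_2$, and $|D^j\zeta|\le C/L$ for $1\le j\le4$. Moving one derivative out of the term $\zeta b_4*D^4v$, we get
$$(\partial_t+\Delta_0^2)(\zeta v)=F+\operatorname{div}G,\qquad|F|+|G|\le C(L^{-1}+L\kappa)M(t-a)^{-3/4}.$$
The kernel of $e^{-t\Delta_0^2}$ has the form $\Gamma_t(x)=t^{-1/2}\Gamma_1(t^{-1/4}x)$, with $\Gamma_1$ a Schwartz function. Thus $\|\Gamma_t\|_{L^1}\le C$ and $\|D\Gamma_t\|_{L^1}\le Ct^{-1/4}$. Duhamel's formula proves (b), because
$$\int_a^t\big(1+(t-s)^{-1/4}\big)(s-a)^{-3/4}ds\le C.\qquad\square$$

## 3. Flatness controls the flow

**Proposition 3.1.** *There are $\varepsilon_0,c_0>0$ with the following property. Let $f$ be a bounded flow on $[0,T]$, with $T\le c_0\rho^4$. If $f(0)$ is $(\varepsilon,\rho)$-flat and $\varepsilon\le\varepsilon_0$, then $|\nabla^jA|\le C_j\varepsilon\,t^{-(j+1)/4}$ for all $j$.*

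*Proof.* The function
$$q(t)=\max_{j\le3}\ \sup_{0\le s\le t}s^{(j+1)/4}\|\nabla^jA(s)\|_\infty$$
is continuous, and $q(0)=0$. We will choose $L$ large, then $\eta$ small, then $\varepsilon_0$ small, and put $c_0=(3L)^{-4}$.

Suppose $q(t)\le\eta$. Rescale so that $t=1$; then $\rho\ge3L$. Write $q=q(1)$. Since $|V|\le C(|\nabla^2A|+|A|^3)$, we have
$$|V(s)|\le Cqs^{-3/4},\qquad|f(s)-f(0)|\le Cqs^{1/4}.\tag{3.1}$$
Put $a=L^{-4}$ and $\kappa=L^4q$. Fix $p$, translate so that $f(p,a)=0$, and let $P$ be the tangent plane at $(p,a)$. If $L^5\eta\le\kappa_0$, the sheet $u$ through $p$ is defined on $D_{2L}\times[a,1]$.

The set $E=X_a(D_L)$ is connected, and its image under $f(0)$ has diameter at most $3L$. By flatness and (3.1), the graph of $u(\cdot,a)$ over $D_L$ lies within distance
$$\delta=3L\varepsilon+Cq/L$$
of an affine plane. This plane passes close to the three graph points over $0,e_1,e_2$. For small $\delta$ it is therefore the graph of an affine map $\ell$ with $|D\ell|\le1$. Hence $|u(\cdot,a)-\ell|\le2\delta$ on $D_L$.

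By (3.1) and $|\partial_tu|\le2|V|$, we also have $|u-\ell|\le2\delta+Cq$ on $D_L\times[a,1]$. Lemma 2.1(b) now gives
$$\sup_{D_2\times[a,1]}|u-\ell|\le C\big(L\varepsilon+(L^{-1}+L^5\eta)q\big).$$
Apply Lemma 2.1(a) with $r=\frac12$ at the point $(\pi_Pf(p,1),1)$. Since $D^2\ell=0$, it bounds each $D^ju$ with $j\ge2$ by a multiple of the same small quantity. Therefore
$$|\nabla^jA|(p,1)\le C_j\big(L\varepsilon+(L^{-1}+L^5\eta)q\big)\qquad(j\ge0).\tag{3.2}$$

Choose $L$ and then $\eta$ so that $C_j(L^{-1}+L^5\eta)\le\frac12$ for $j\le3$. Applying (3.2) at all points and all times up to $t$ shows that
$$q(t)\le\eta\quad\Longrightarrow\quad q(t)\le CL\varepsilon.$$
Choose $\varepsilon_0$ with $CL\varepsilon_0<\eta$. By continuity, $q\le CL\varepsilon$ on $[0,T]$. Then (3.2) gives the estimate for every $j$. $\square$

Together with the continuation criterion, this proves Theorem B(1).

**Corollary 3.2.**

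*(a) If a bounded flow has $|A(s)|\le\Lambda$, then $|\nabla^jA(t)|\le C_j\Lambda(t-s)^{-j/4}$ for $0<t-s\le c_1\Lambda^{-4}$, where $c_1=c_1(m)>0$. On a closed surface the flow exists for at least this long.*

*(b) A $\Lambda$-flow extends continuously to $t=0$ and satisfies*
$$|\nabla^jA|\le C_j\Lambda(1+\Lambda)^jt^{-(j+1)/4},\qquad|f(t)-f(0)|\le C\Lambda(1+\Lambda)^2t^{1/4}.$$

*Proof.* By (2.2) and scaling, a complete immersion with $|A|\le\Lambda$ is $(C\Lambda\rho,\rho)$-flat whenever $\Lambda\rho$ is small. Proposition 3.1 with $\rho^4=(t-s)/c_0$ gives (a). For (b), apply (a) with $t-s$ a small multiple of $(1+\Lambda)^{-4}t$, and integrate the resulting bound for $V$. $\square$

## 4. Stability

**Lemma 4.1.** *Let $F,\tilde F$ be smooth immersions of $\Sigma$ with $|A|,|\tilde A|\le\kappa$. Let $\phi$ be a homeomorphism with $\|\tilde F\circ\phi-F\|_\infty\le\kappa$, and put*
$$w(p)=\operatorname{dist}\big(\tilde F(\phi(p)),F(B_1(p))\big).$$
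*If $\kappa$ is small, depending only on $m$, then the tangent planes of $F$ at $p$ and of $\tilde F$ at $\phi(p)$ make an angle at most $C\kappa$. Moreover $\tilde F\circ\psi=F+\nu$, where $\psi$ is a diffeomorphism homotopic to $\phi$ and $\nu$ is a normal field with $|\nu|\le\sup w$ and $|d\nu|\le C\kappa$. The higher derivatives of $\nu$ are bounded in terms of bounds for the derivatives of $A$ and $\tilde A$.*

*Proof.* Take the sheets of $F$ at $p$ and of $\tilde F$ at $\phi(p)$, each over its own tangent plane. The set $\phi^{-1}(\tilde X(D_1))$ is connected and contains $p$. Its image under $F$ is at distance less than 2 from $F(p)$. By (2.2), it lies in $X(D_2)$. So the unit graph disc of $\tilde F$ lies within $C\kappa$ of both affine tangent planes. This gives the angle bound.

Both surfaces are therefore locally graphs over one plane, with $C^2$ norm at most $C\kappa$. The nearest point projection from the second graph to the first is a local diffeomorphism. These local projections define a global map $\Pi$, which sends $\phi(p)$ to the unique point of $B_1(p)$ realizing $w(p)$.

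The map $\Pi\circ\phi$ moves points by at most $C\kappa$, so it is homotopic to the identity. Thus $\Pi$ is a covering of degree $\pm1$, hence a diffeomorphism. Put $\psi=\Pi^{-1}$. The bounds for $\nu$ follow from the implicit function theorem in the local graphs. $\square$

**Proof of Theorem B(2).** Write $d(t)=d_F(f(t),\tilde f(t))$.

*Step 1: a growth factor independent of the ratio of the times.* We claim that there is $C_*=C_*(m)\ge2$ with the following property. For every $\sigma\in(0,\frac12]$ there is $\eta>0$ such that, if $\Lambda_0\le\eta$, then
$$d(\sigma^4t)\le\eta t^{1/4}\quad\Longrightarrow\quad d(t)\le C_*d(\sigma^4t).\tag{4.1}$$

Scale so that $t=1$, and put $a=\sigma^4$ and $I=[a,1]$. Let $\phi$ be a homeomorphism homotopic to the identity with $\delta'=\|\tilde f(a)\circ\phi-f(a)\|_\infty\le2\eta$. By Corollary 3.2(b), $|\tilde f\circ\phi-f|\le C\eta$ on $I$. The hypotheses of Lemma 4.1 and Section 2 hold on $I$ with $\kappa=C\eta\sigma^{-4}$. Let $w(p,s)$ be the function of Lemma 4.1 at time $s$, and let $M=\sup_{\Sigma\times I}w$. Note that $w(\cdot,a)\le\delta'$.

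Fix $p$. Let $u,\tilde u$ be the sheets through $p$ and $\phi(p)$ over the tangent plane of $f(a)$ at $p$. By connectedness and (2.2),
$$\phi^{-1}(\tilde X_s(D_L))\subset X_s(D_{L+1}).$$
So for $x\in D_L$ and $p'=\phi^{-1}(\tilde X_s(x))$, the ball $B_1(p')$ lies in the sheet $u$. The rest of this sheet is at distance at least $\frac12$ from $f(p',s)$. Hence $w(p',s)$ is the distance from $x+\tilde u(x,s)$ to the graph of $u(\cdot,s)$, and
$$w(p',s)\le|u-\tilde u|(x,s)\le2w(p',s).$$
Lemma 2.1(b) gives $w(p,s)\le C\delta'+C(L^{-1}+L\kappa)M$.

Choose $L$, and then $\eta$, so that the coefficient of $M$ is at most $\frac12$. Taking the supremum over $p$ and $s$ gives $M\le2C\delta'$. Lemma 4.1 gives $d(1)\le M$. Taking the infimum over $\phi$ proves (4.1).

*Step 2: iteration.* Fix $\sigma=C_*^{-2}$. By Corollary 3.2(b), we can choose $\Lambda_0\le\eta$ so small that $d(s)\le\delta+\frac\eta2s^{1/4}$ for all $s$. Put $r_k=\sigma^kt^{1/4}$.

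If $\delta>\eta r_0/2$, then $d(t)\le2\delta$. Otherwise, let $n$ satisfy $\delta\le\eta r_n/2$. Then $d(r_k^4)\le\eta r_k$ for all $k\le n$. Applying (4.1) $n$ times gives
$$d(t)\le C_*^n\eta r_n=\eta(r_0r_n)^{1/2}.$$
If $\delta>0$, take $n$ maximal, so that $r_n\le2\delta/(\eta\sigma)$. If $\delta=0$, let $n\to\infty$. This proves the estimate.

*Step 3: the case $\delta=0$.* Fix $s>0$. Since $d(s)=0$, Lemma 4.1 gives, after rescaling, uniformly bi-Lipschitz diffeomorphisms $\psi_k$, homotopic to the identity, with $\tilde f(s)\circ\psi_k\to f(s)$ uniformly. A subsequence converges to a homeomorphism $\psi^s$ with $\tilde f(s)\circ\psi^s=f(s)$. It is a diffeomorphism because both maps are immersions. By uniqueness for smooth data, $\tilde f\circ\psi^s=f$ on $[s,T]$.

Only finitely many homeomorphisms $\psi$ satisfy $\tilde f(T)\circ\psi=f(T)$. Indeed, each is determined by its value at one point, and the fibres of $\tilde f(T)$ are finite. So a single $\psi$ works for a sequence $s\to0$. $\square$

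**Lemma 4.2.** *Let $f_k$ be $\Lambda$-flows on $(0,T]$ that are $\Lambda_0$-flows on a fixed interval $(0,T_1]$. Suppose $f_k(0)\to f_0$ uniformly. Then there are diffeomorphisms $\psi_k$, homotopic to the identity, such that a subsequence of $f_k\circ\psi_k$ converges to a $\Lambda$-flow $f$. The convergence is smooth for $t>0$ and uniform on $\Sigma\times[0,T]$. In particular, $d_F(f(0),f_0)=0$.*

*Proof.* By Theorem B(2), the sequence $f_k(T_1)$ is Cauchy for $d_F$. Fix a large $k_0$. By Lemma 4.1, for $k\ge k_0$ we can write $f_k(T_1)\circ\psi_k=f_{k_0}(T_1)+\nu_k$. These immersions are bounded in every $C^j$, and their metrics are uniformly bounded below. By Corollary 3.2(b), the same holds on compact subintervals of $(0,T]$. The Arzelà–Ascoli theorem gives the limit. The convergence is uniform up to $t=0$ because $|f_k(t)-f_k(0)|\le C(\Lambda)t^{1/4}$. $\square$

Decrease $\varepsilon_0$ so that the flows in Theorem B(1) are $\Lambda_0$-flows. Lemma 4.2 then proves Theorem B(3).

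## 5. Total curvature on intrinsic balls

**Lemma 5.1.** *Let $f$ be a complete smooth immersion with $f(p)=0$. Put $d=\operatorname{dist}_g(p,\cdot)$, $B_r=B_r(p)$ and $e=\int_{B_r}|A|^2d\mu$. Then*
$$\Big(\pi-\frac e2\Big)r^2\le\mu(B_r)\le\Big(\pi+\frac e4\Big)r^2,\qquad\int_{B_r}\frac{d-|f|}{d^3}\,d\mu\le\frac32e.\tag{5.1}$$
*Let $Z_s=B_{2s}\setminus B_{s/2}$. If $\int_{Z_s}|A|^2d\mu\le1$ and $d(x)=s$, then*
$$\Big(1-\frac{|f(x)|}s\Big)^3\le128\int_{Z_s}\frac{d-|f|}{d^3}\,d\mu.\tag{5.2}$$

*Proof.* The upper area bound is the classical inequality of Fiala and Hartman. In geodesic polar coordinates the Jacobian satisfies $J''=-KJ$, $J(0)=0$ and $J'(0)=1$. On each ray, up to distance $r$ or the cut point, this gives $J(s)\le s\big(1+\int|K|J\big)$. Integrate over the rays and use $|K|\le\frac12|A|^2$.

Let $\tau=df(\nabla d)$, which is a unit tangent vector almost everywhere. Put $\omega=2-2\langle f,\tau\rangle/d$. Since $|f|\le d$,
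$$\omega\ge\Big|\tau-\frac fd\Big|^2\ge\frac{|f^\perp|^2}{d^2},\qquad\omega\ge\frac{2(d-|f|)}d.$$
Test the identity $\Delta_gf=H$ with $\varphi f$, where $\varphi=(\max(d,s)^{-2}-r^{-2})_+$ and $0<s<r$. This gives
$$\frac{2\mu(B_s)}{s^2}+\int_{B_r\setminus B_s}\frac\omega{d^2}\,d\mu=\frac{2\mu(B_r)}{r^2}-\int\varphi\langle f,H\rangle\,d\mu.$$
On $B_r\setminus B_s$ we have
$$|\varphi\langle f,H\rangle|\le d^{-1}\omega^{1/2}|H|\le\tfrac12\omega d^{-2}+|A|^2.$$
The contribution of $B_s$ to the last integral tends to zero as $s\to0$. Hence
$$2\pi+\frac12\int_{B_r}\frac\omega{d^2}\,d\mu\le\frac{2\mu(B_r)}{r^2}+e.$$
Together with the upper area bound, this proves (5.1).

For (5.2), let $\lambda=1-|f(x)|/s$. The function $d-|f|$ is nonnegative and 2-Lipschitz. It is therefore at least $\lambda s/2$ on $B_{\lambda s/4}(x)\subset Z_s$. By (5.1), this ball has area at least $\lambda^2s^2/8$. Since $d\le2s$ on $Z_s$, the integral is at least $\lambda^3/128$. $\square$

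**Proposition 5.2.** *For every $\varepsilon>0$ there is $\beta>0$ such that every complete smooth immersion satisfying $(\mathrm E_{\beta,\rho})$ is $(\varepsilon,\rho/100)$-flat.*

*Proof.* We show that the image is locally almost convex. Being two-dimensional, it must then be almost planar.

Let $\rho=1$ and let $\beta$ be small. Put $\lambda=6\beta^{1/3}$. By Lemma 5.1, balls of radius $r\le1$ have area between $2r^2$ and $4r^2$, and
$$|f(x)-f(y)|\ge(1-\lambda)\operatorname{dist}_g(x,y)\quad\text{if }\operatorname{dist}_g(x,y)\le\tfrac12.\tag{5.3}$$
Let $E$ be connected, with $p\in E$ and $0<r=\operatorname{diam}f(E)\le1/100$. We may assume that $E$ is closed. By (5.3), $E$ contains no point at distance $2r$ from $p$. Hence $E\subset B_{2r}(p)$.

Let $x,y\in B_R(p)$ with $R\le\frac14$. A minimizing geodesic between them has length $l\le2R$ and lies in $B_{2R}(p)$. Parametrize its image by $\gamma:[0,1]\to\mathbb R^m$ with constant speed. By (5.3),
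$$\int_0^1\big|\gamma'-(\gamma(1)-\gamma(0))\big|^2=l^2-|f(x)-f(y)|^2\le2\lambda l^2.$$
So the segment $[f(x),f(y)]$ lies within $3\sqrt\lambda R$ of $f(B_{2R}(p))$.

Every point of a tetrahedron lies on a segment joining two opposite edges. Applying the last estimate twice, every tetrahedron with vertices in $f(E)$ lies within $\delta r$ of $f(B_{8r}(p))$, where $\delta=18\sqrt\lambda$. By the area bounds, $B_{8r}(p)$ is covered by $C\delta^{-2}$ balls of radius $\delta r$. Therefore the tetrahedron has three-dimensional volume at most $C\delta r^3$.

Choose $y_0,\dots,y_3\in f(E)$ successively, with $y_i$ at maximal distance $a_i$ from the affine span of the previous points. Then $a_1\ge a_2\ge a_3$, and the tetrahedron they span has volume $a_1a_2a_3/6$. Thus $f(E)$ lies within $a_3\le C\delta^{1/3}r$ of a plane through $y_0,y_1,y_2$. $\square$

**Lemma 5.3.** *We have $0<\beta_m\le8\pi$ and $\beta_3=8\pi$.*

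*Proof.* The round sphere gives $\beta_m\le8\pi$. Consider a complete Willmore surface with all $\nabla^jA$ bounded and with $\int|A|^2$ small. By Proposition 5.2 it is $(\varepsilon_0,\rho)$-flat for every $\rho$. Proposition 3.1, applied to the stationary flow, gives $|A|\le Ct^{-1/4}$ for all $t$. So $A=0$, and $\beta_m>0$.

A closed surface in $\mathbb R^3$ has $\int|A|^2\ge2\int|K|\ge8\pi$. By Müller and Šverák [MS, §4], a complete connected noncompact oriented surface in $\mathbb R^3$ with $\int|A|^2<8\pi$ is embedded and conformally equivalent to $\mathbb C$. By Li [Li, Theorem 1.1], a complete Willmore embedding $\mathbb C\to\mathbb R^3$ with $\int|A|^2<\infty$ is a plane. Hence $\beta_3=8\pi$. $\square$

## 6. Smooth data below the threshold

**Lemma 6.1.** *There is an absolute constant $r_0>0$ with the following property. Let $f$ be a $\Lambda$-flow, smooth up to $t=0$, such that $f_0=f(0)$ satisfies $(\mathrm E_{\beta,1})$ with $\beta\le8\pi$. Let $U_p$ be the component of $\{|f_0-f_0(p)|<r_0\}$ containing $p$. As long as $\|f(t)-f_0\|_\infty<r_0$,*
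$$\int_{U_p}|A|^2d\mu_t+\int_0^t\!\!\int_{U_p}|V|^2d\mu\,ds\le\beta\exp\big(Ct+C\Lambda^2\sqrt t\big).\tag{6.1}$$

*Proof.* All balls in this proof are taken at time zero.

*Step 1: a cutoff.* The annuli $Z_{4^{-i}}$ about $p$, $i\ge1$, are disjoint. At most $8\pi$ of them have $\int|A|^2>1$. By (5.1), at most $12\pi\cdot2^{10}$ of them have integral at least $2^{-10}$ in (5.2). So there are an absolute constant $r_0$ and a radius $r\in[8r_0,\frac14]$ such that
$$|f_0-f_0(p)|\ge r/2\ge4r_0\quad\text{on }\partial B_r(p).$$
Put $\Omega=B_r(p)$. Then $B_{r_0}(p)\subset U_p\subset\Omega$.

The set $\Omega$ is covered by an absolutely bounded number of sets $U_{p_i}$. To see this, take a maximal $r_0$-separated subset $\{p_i\}$ of $\Omega$. The balls $B_{r_0/2}(p_i)$ are disjoint and lie in $B_1(p)$. At most $8\pi$ of them have $\int|A|^2>1$. By (5.1), each of the others has area at least $r_0^2/2$, while $\mu(B_1(p))\le3\pi$.

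Choose a smooth $\zeta:\mathbb R^m\to[0,1]$ with $\zeta(z)=1$ for $|z|\le2r_0$ and $\zeta(z)=0$ for $|z|\ge3r_0$. Put $\gamma=\mathbf 1_\Omega\,\zeta(f-f_0(p))$. This function is smooth and equals 1 on $U_p$. It satisfies
$$|\nabla\gamma|\le C,\qquad|\nabla^2\gamma|\le C(1+|A|),\qquad|\partial_t\gamma|\le C|V|.$$

*Step 2: the energy inequality.* Let $\eta=\gamma^4$. From (2.1) and integration by parts,
$$\frac d{dt}\int\eta|H|^2+2\int\eta|V|^2=\int|H|^2\partial_t\eta+\int\langle4\nabla_{\nabla\eta}H+2H\Delta\eta,V\rangle.$$
The variation formula for the Gauss curvature gives
$$\frac d{dt}\int\eta K=\int K\partial_t\eta+\frac12\int\langle\partial_tg,\nabla^2\eta-g\Delta\eta\rangle.$$
Since $|A|^2=|H|^2-2K$, the quantity $y=\int\gamma^4|A|^2$ satisfies
$$y'+2\int\gamma^4|V|^2\le C\int\gamma^2|V|\big(\gamma|A|^2+\gamma|\nabla H|+|A|\big).$$
Integration by parts and $|\Delta H|\le|V|+C|A|^3$ give
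$$\int\gamma^2|\nabla H|^2\le C\int\gamma^2|A||V|+C\int_\Omega(|A|^4+|A|^2).$$
Applying Young's inequality twice, we obtain
$$y'+\int\gamma^4|V|^2\le C\int_\Omega(|A|^4+|A|^2)\le C(1+\Lambda^2t^{-1/2})\int_\Omega|A|^2.$$

Let $e(t)$ be the supremum over $p$ of the left side of (6.1). Since $y(0)\le\beta$, the covering in Step 1 gives
$$e(t)\le\beta+C\int_0^t(1+\Lambda^2s^{-1/2})e(s)\,ds.$$
Gronwall's inequality proves (6.1). $\square$

For a $\Lambda$-flow, the pointwise bounds give only $|\partial_tg|\le C(\Lambda)/t$, which is not integrable. The next lemma gains integrability from the dissipation.

**Lemma 6.2.** *Let $f$ be a $\Lambda$-flow on $(0,T]$ and let $S\subset\Sigma$. Let $U$ be an open set containing $B^{g(t)}_{t^{1/4}}(p)$ for all $p\in S$ and $0<t\le T$. Then*
$$\int_0^T\sup_S|\partial_tg|_g\,dt\le C_\Lambda(\Lambda^2+\mathcal D),\qquad\mathcal D=\int_0^T\!\!\int_U|V|^2d\mu\,dt.$$
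*The constant $C_\Lambda$ depends only on $m$ and an upper bound for $\Lambda$.*

*Proof.* Put $\mathcal D_t=\int_{t/2}^t\int_U|V|^2$. By Fubini's theorem, $\int_0^T\mathcal D_t\,dt/t\le\mathcal D$.

Let $r=\theta t^{1/4}$, where $\theta\le\frac12$ is small in terms of the bound for $\Lambda$. By Corollary 3.2(b), the flow on $[t-r^4,t]$, rescaled by $1/r$, satisfies the hypotheses of Section 2 with $L=10$. Apply Lemma 2.1(a) to $v=\partial_tu$ on a cylinder of radius $\frac12$, and use $V=v^\perp$. Scaling back, we get
$$\sup_S|\nabla^jV(t)|^2\le C_\Lambda t^{-(3+j)/2}\mathcal D_t\qquad(j\le2).$$
Let $a(t)=\sup_S|A|$ and $b(t)=\sup_S|V|$. The function $a$ is locally Lipschitz. By (2.1) and the last estimate,
$$\int_0^T\big(t^{1/2}b^2+t^{3/2}|a'|^2\big)dt\le C_\Lambda\mathcal D.$$

We now use Hardy's inequality. For $s>0$, integration by parts gives
$$\int_s^Tt^{-1/2}a^2\le2T^{1/2}a(T)^2+4\int_s^Tt^{1/2}a|a'|\le2\Lambda^2+\frac12\int_s^Tt^{-1/2}a^2+8\int_s^Tt^{3/2}|a'|^2.$$
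Hence $\int_0^Tt^{-1/2}a^2\le4\Lambda^2+C_\Lambda\mathcal D$. Finally, on $S$ we have $|\partial_tg|\le2ab\le t^{-1/2}a^2+t^{1/2}b^2$. $\square$

**Proposition 6.3.** *For $0<\beta<\beta_m$ there are $c,\Lambda,\Theta>0$, depending only on $m$ and $\beta$, with $\Lambda,\Theta\to0$ as $\beta\to0$, such that the following holds. The flow from a smooth immersion of $\Sigma$ satisfying $(\mathrm E_{\beta,\rho})$ exists on $[0,c\rho^4]$, and there*
$$|A|\le\Lambda t^{-1/4},\qquad e^{-\Theta}g(0)\le g(t)\le e^\Theta g(0).$$

*Proof.* Let $\rho=1$. For small $\beta$, existence and the curvature bound follow from Proposition 5.2 and Theorem B(1), with $\Lambda\to0$ as $\beta\to0$. For general $\beta$ we argue by contradiction.

*Step 1: an ancient limit.* Fix $\beta'\in(\beta,\beta_m)$. For each integer $k\ge1$, choose $\tau_k\in(0,1]$ so small that two conditions hold for $\Lambda=k$ and $t\le\tau_k$: the right side of (6.1) is at most $\beta'$, and the displacement bound in Corollary 3.2(b) is at most $r_0/4$.

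Suppose that existence or the curvature bound fails for every pair $(\Lambda,c)=(k,\tau_k)$. By Corollary 3.2(a), the curvature is unbounded at a finite maximal time. So there are flows $f_k$, with initial data satisfying $(\mathrm E_{\beta,1})$, and first times $t_k\le\tau_k$ at which $t^{1/4}\|A\|_\infty=k$. Let the maximum be attained at $p_k$.

Rescale about $(p_k,t_k)$ by the factor $kt_k^{-1/4}\to\infty$. The rescaled flows have $|A|\le2$ on $[-k^4/2,0]$. By Corollary 3.2(a), they subconverge to a bounded flow on $M\times(-\infty,0]$, with $M$ oriented and $|A|\le2$. This flow has $|A|=1$ at the base point at time zero.

Consider a compact connected subset of $M$ containing the base point. For large $k$, it corresponds to a connected set containing $p_k$ whose image under $f_k(t_k)$ has diameter less than $r_0/4$. By the displacement bound, that set lies in $U_{p_k}$. Lemma 6.1 and scale invariance give
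$$\sup_{t\le0}\int_M|A|^2d\mu_t\le\beta',\qquad\int_{-\infty}^0\int_M|V|^2d\mu\,dt\le\beta'.\tag{6.2}$$

*Step 2: a stationary limit.* For this ancient flow, put $\lambda_i=\sup_{t\le-i}\|A(t)\|_\infty$. Then $\lambda_i>0$, since otherwise Corollary 3.2(a) would give $A(0)=0$. Choose a point at a time $s_i\le-i$ where $|A|\ge\lambda_i/2$. Rescale the flow on $(-\infty,s_i]$ about this point by $\lambda_i$.

The resulting ancient flows have $|A|\le1$, and Corollary 3.2(a) bounds all derivatives of $A$ uniformly. By (6.2), their total dissipation tends to zero. A subsequence therefore converges to a complete oriented Willmore surface with all $\nabla^jA$ bounded. It has $|A|\ge\frac12$ at one point and $\int|A|^2\le\beta'<\beta_m$. This contradicts the definition of $\beta_m$.

*Step 3: the metric.* Decrease $c$ so that, for $t\le c$, the right side of (6.1) is at most $2\beta$ and
$$t^{1/4}+2\|f(t)-f(0)\|_\infty<r_0.$$
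Then $B^{g(t)}_{t^{1/4}}(p)\subset U_p$. Lemma 6.2 with $S=\{p\}$ and $U=U_p$ gives
$$\int_0^c|\partial_tg|_g(p,t)\,dt\le\Theta:=C_\Lambda(\Lambda^2+2\beta).$$
This proves the metric bounds, and $\Theta\to0$ as $\beta\to0$. $\square$

## 7. Weak data and the parametric gauge

We use the following estimate of Müller–Šverák and Hélein [MS, Hél]; see also [KLi, §2].

> There is $\beta_*=\beta_*(m)>0$ with the following property. Let $\Phi$ be a $W^{2,2}$ conformal immersion of a disc, with metric $e^{2\lambda}|dz|^2$, $\lambda\in L^\infty$, and $\int|A|^2d\mu\le\beta_*$. Then $\lambda=v+w$, where $w$ is harmonic, $v$ is continuous, and $|v|\le C\int|A|^2d\mu$.

Say that $F_k\to\Phi_0$ *strongly* if $F_k\to\Phi_0$ in $W^{2,2}$ and $g_{F_k}\to g_{\Phi_0}$ uniformly. The densities $|A|^2d\mu$ and $|H|^2d\mu$ then converge in $L^1$. Consequently, for every $\beta'>\beta$,
$$\Phi_0\text{ satisfies }(\mathrm E_{\beta,\rho})\ \Longrightarrow\ F_k\text{ satisfies }(\mathrm E_{\beta',\rho/2})\text{ for large }k.\tag{7.1}$$

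The next lemma is known; compare [KLi]. We recall the mollification argument, which goes back to Schoen and Uhlenbeck.

**Lemma 7.1.** *Every weak conformal immersion is a strong limit of smooth immersions. In particular, it satisfies $\int|A|^2d\mu=4W-4\pi\chi(\Sigma)$.*

*Proof.* Mollify $\Phi_0$ at scale $1/k$ in finitely many charts, and patch with a partition of unity. The resulting maps $F_k$ are uniformly Lipschitz and converge in $W^{2,2}$. In coordinates, the Poincaré inequality on $D=D_{C/k}(x)$ gives
$$\frac1{|D|}\int_D|DF_k(x)-D\Phi_0(y)|^2dy\le C\int_D|D^2\Phi_0|^2+Ck^{-2},$$
where $C$ may depend on $\Phi_0$ and the charts. The right side tends to zero uniformly in $x$. So $g_{F_k}(x)$ is close to $g_{\Phi_0}(y)$ for some $y$ near $x$. Since $g_{\Phi_0}$ is continuous, the metrics converge uniformly. The last assertion follows from the Gauss–Bonnet theorem for $F_k$. $\square$

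**Lemma 7.2.** *Let $(\Phi_k,h_k)$ and $(\Phi_0,h_0)$ be weak conformal immersions. Suppose that $h_k\to h_0$ smoothly, $\Phi_k\rightharpoonup\Phi_0$ in $W^{1,2}$, and $\limsup W(\Phi_k)\le W(\Phi_0)$. Then $\Phi_k\to\Phi_0$ strongly.*

*Proof.* It suffices to argue along subsequences. We may assume that the measures $|A_k|^2d\mu_k$ converge weakly. Let $S$ be the finite set of atoms of the limit that have mass at least $\beta_*$.

Near a point outside $S$, take isothermal coordinates for $h_k$ converging smoothly to such coordinates for $h_0$. Write $\lambda_k=v_k+w_k$ as above. The areas are bounded, because $\Phi_k$ is bounded in $W^{1,2}$. Hence $\int e^{2w_k}$ is bounded, and the harmonic functions $w_k$ are locally bounded above. If they were not locally bounded below, Harnack's inequality would give $w_k\to-\infty$ locally uniformly along a subsequence. Then $d\Phi_0$ would vanish on an open set, which is impossible. So $\alpha_k$ is locally bounded on $\Sigma\setminus S$.

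The equation $\Delta_{h_k}\Phi_k=e^{2\alpha_k}H_k$ now gives weak convergence in $W^{2,2}_{\rm loc}(\Sigma\setminus S)$. Along a subsequence, $d\Phi_k$ and $\alpha_k$ converge almost everywhere. Therefore the tensors
$$\mathcal A_k=e^{-\alpha_k}A_k=e^{-\alpha_k}(\nabla_{h_k}^2\Phi_k)^\perp$$
converge weakly to $\mathcal A_0$ in $L^2_{\rm loc}(\Sigma\setminus S)$. Their norms are given by
$$\|\mathcal A_k\|^2_{L^2(h_k)}=4W(\Phi_k)-4\pi\chi(\Sigma).$$
The energy hypothesis thus forces $\mathcal A_k\to\mathcal A_0$ in $L^2(\Sigma)$.

It follows that $S$ is empty and that the $\alpha_k$ are uniformly bounded. On small discs the functions $v_k$ are uniformly small, while the $w_k$ are bounded and harmonic. So the $\alpha_k$ are equicontinuous, and they converge uniformly to $\alpha_0$. Finally, $\Delta_{h_k}\Phi_k=e^{\alpha_k}\operatorname{tr}_{h_k}\mathcal A_k$ converges in $L^2$. Elliptic estimates give convergence in $W^{2,2}$. $\square$

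### Proof of Theorem A

The statements about $\beta_m$ are Lemma 5.3.

**Step 1: the normal flow.** Let $F_k\to\Phi_0$ be as in Lemma 7.1, and let $f_k$ be the flow starting at $F_k$. Apply (7.1) and Proposition 6.3 with $\beta'=\min\{2\beta,(\beta+\beta_m)/2\}$. This defines $\Lambda$, $\Theta$ and $T=c\rho^4$ such that, for large $k$, the flow $f_k$ satisfies the conclusions of Proposition 6.3 on $[0,T]$.

We may also apply (7.1) with an arbitrarily small energy bound and a correspondingly small radius. Thus, on short time intervals independent of large $k$, the same conclusions hold with arbitrarily small $\Lambda$ and $\Theta$.

Lemma 4.2 gives a limit $f=\lim f_k\circ\psi_k$. It is a $\Lambda$-flow on $(0,T]$ and a $\Lambda_0$-flow for short time. It satisfies $W(f(t))\le W(\Phi_0)$.

By the metric bounds, a subsequence of $\psi_k$ converges uniformly to a homeomorphism $\phi$ homotopic to the identity. We have $f(0)=\Phi_0\circ\phi$, and
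$$\phi:(\Sigma,g(t))\to(\Sigma,g_{\Phi_0})\ \text{ is }e^{\Theta/2}\text{-bi-Lipschitz}.\tag{7.2}$$
The bi-Lipschitz constant in (7.2) tends to 1 as $t\to0$. In particular, $\phi$ is $e^\Theta$-quasiconformal, with dilatation tending to 1.

Since $\iint|V|^2\le2W(\Phi_0)$, Lemma 6.2 with $S=U=\Sigma$ gives
$$\int_0^T\sup_\Sigma|\partial_tg|_g\,dt<\infty.\tag{7.3}$$

**Step 2: the gauge.** Fix a set $Z\subset\Sigma$ consisting of three points in genus zero, one point in genus one, and no points otherwise. We construct a smooth family of diffeomorphisms $\psi_t$, $0<t\le T$, homotopic to the identity, such that $\Phi(t)=f(t)\circ\psi_t$ is a parametric flow and $\phi\circ\psi_t$ fixes $Z$ pointwise.

In genus zero, put $h(t)=h_0$. Let $\psi_t:(\Sigma,h_0)\to(\Sigma,g(t))$ be the orientation-preserving conformal map that agrees with $\phi^{-1}$ on $Z$. It depends smoothly on $t$.

In positive genus, let $\hat h(t)$ be the normalized metric conformal to $g(t)$. It depends smoothly on $t$. There is an $L^2(\hat h)$-orthogonal decomposition
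$$\partial_t\hat h=k+\mathcal L_Y\hat h,$$
with $k$ TT and $Y$ a smooth time-dependent vector field [Tr]. Let $\psi_t$ be the flow of $-Y$ with $\psi_T=\mathrm{id}$, and put $h=\psi_t^*\hat h$. Then $\partial_th=\psi_t^*k$ is TT. Since $k$ is orthogonal to conformal variations,
$$\|\partial_th\|_{L^2(h)}\le\operatorname{Area}(h)^{1/2}\sup_\Sigma|\partial_tg|_g.\tag{7.4}$$
On a torus, TT tensors are parallel. So all the $h(t)$ have the same connection and the same translations. Composing $\psi_t$ with translations, we arrange that $\phi\circ\psi_t$ fixes $Z$.

If $\Phi_0$ is smooth, we apply this construction directly to the flow of Proposition 6.3, with $\phi=\psi_0=\mathrm{id}$. The result is smooth up to $t=0$.

**Step 3: the estimates.** A quasiconformal map between closed hyperbolic surfaces changes the lengths of closed geodesics by at most its dilatation [Wo, Lemma 3.1]. The same holds for flat tori of area one, where squared length equals extremal length. Together with (7.2), this proves part 2.

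**Step 4: the initial values.** Suppose the genus is positive. The injectivity radius of $h(t)$ is bounded below by Step 3. Cauchy's estimates for holomorphic quadratic differentials therefore bound $\|\nabla_h^j\partial_th\|_\infty$ by a time-independent multiple of $\|\partial_th\|_{L^2(h)}$. By (7.3) and (7.4), each of these norms is integrable in time. Hence $h(t)$ converges smoothly to a normalized metric $\bar h$ as $t\to0$. In genus zero, put $\bar h=h_0$.

The maps $\phi\circ\psi_t:(\Sigma,\bar h)\to(\Sigma,h_0)$ fix $Z$, are homotopic to the identity, and have dilatation tending to 1. By compactness of normalized quasiconformal maps, every sequence $t\to0$ has a subsequence along which they converge uniformly to a conformal diffeomorphism. Only one conformal diffeomorphism $\theta$ fixes $Z$ and is homotopic to the identity. So $\phi\circ\psi_t\to\theta$ uniformly. The map $\theta$ is the identity in genus zero, and an isometry in positive genus.

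Replace $\psi_t$ by $\psi_t\circ\theta^{-1}$ and $h(t)$ by $\theta_*h(t)$. Then $h(t)\to h_0$ smoothly and $\phi\circ\psi_t\to\mathrm{id}$ uniformly. Since $f(t)\to\Phi_0\circ\phi$ uniformly, we get $\Phi(t)\to\Phi_0$ uniformly. The areas are bounded by (7.2), so $\Phi(t)\rightharpoonup\Phi_0$ in $W^{1,2}$. As $W(\Phi(t))\le W(\Phi_0)$, Lemma 7.2 proves part 1.

**Step 5: uniqueness.** Let $(\Phi',h')$ be as in part 3. By Lemma 7.2, $\Phi'(s)\to\Phi_0$ strongly as $s\to0$. Integrating the tangential velocity, we reparametrize $\Phi'$ by an isotopy to obtain a flow $f'$.

By (7.1), for any $\beta_1>0$ there is $\rho_1>0$ such that $f'(s)$ satisfies $(\mathrm E_{\beta_1,\rho_1})$ for all small $s$. Take $\beta_1$ small, apply Proposition 6.3 from time $s$, and let $s\to0$. This shows that $f'$ is a $\Lambda_0$-flow for short time. Also $d_F(f'(0),\Phi_0)=0$.

By Theorem B(2) and uniqueness for smooth data, $f'$ and $f$ differ by a fixed diffeomorphism homotopic to the identity on their whole common time interval. Hence $\Phi'(t)=\Phi(t)\circ\theta_t$, where $\theta_t:(\Sigma,h'(t))\to(\Sigma,h(t))$ is a smooth family of conformal diffeomorphisms homotopic to the identity.

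In genus zero there are no nonzero TT tensors. So $h'=h=h_0$, and $\theta_t$ is a Möbius map.

In positive genus, $h'=\theta_t^*h$. Write $\partial_t\theta_t=Y\circ\theta_t$. Then
$$\mathcal L_Yh=(\theta_t)_*\partial_th'-\partial_th.$$
The right side is TT and the left side is orthogonal to all TT tensors, so both vanish. Thus $Y=0$ in genus at least two, and $Y$ generates translations in genus one.

In both cases $h'(t)=\theta_{t_0}^*h(t)$ for any fixed $t_0$. Letting $t\to0$ shows that $\theta_{t_0}$ is an isometry of $h_0$ homotopic to the identity. It is therefore the identity in genus at least two and a translation in genus one. In particular $h'=h$. This proves part 3. $\square$
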